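\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\eps{\varepsilon}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\R{\mathbb R}
\def\EE{\mathbb E}
\def\FF{\mathbb F}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\ha{\hat\alpha}
\def\hl{\hat\lambda}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\centerline{\Large\bf Instability of shear layers and Prandtl's boundary layers}
\medskip
\centerline{\Large\bf without forcing}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsection*{Abstract}

We study smooth, exponentially converging shear layers of the incompressible Navier Stokes equations above a wall, at small viscosity $\nu$. We prove that every nonzero layer is nonlinearly unstable for the equations with no forcing term. Perturbations of size $\nu^N$ in $H^s$ reach the size $\nu^{1/4}$ in $L^\infty$, and a size of order one if the profile is unstable for Euler equations. No analyticity, genericity or spectral assumption is made. This removes the force and the loss $\nu^\theta$ from theorems of Bian and Grenier. We deduce the instability of Prandtl's shear layers among exact solutions, and we show that in three dimensions the amplitude $\nu^\theta$ is reached for every $\theta>0$.

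\section{Introduction}

Our subject is the stability of a shear flow along a wall, when the viscosity is small and no force acts on the fluid. The equations are
\beq\label{NS}
\partial_tV+(V\cdot\nabla)V+\nabla p-\nu\Delta V=0,\qquad \nabla\cdot V=0,\qquad V|_{y=0}=0.
\eeq
They are posed in the half plane $\Omega_\infty=\R\times\R_+$ or in $\Omega_L=(\R/L\mathbb Z)\times\R_+$.

We call {\it profile} a smooth real function $U\not\equiv0$ on $[0,\infty)$, with bounded derivatives, which vanishes at $0$ and converges exponentially fast to some $U_+\in\R$. It generates the solution $U^\nu(t,y)e_1$ of \eqref{NS}, where
\beq\label{heat}
\partial_tU^\nu=\nu\partial_y^2U^\nu,\qquad U^\nu(t,0)=0,\qquad U^\nu(0,y)=U(y).
\eeq
The profile is {\it compatible} if $U^\nu$ is smooth up to the corner $t=y=0$, that is if $U^{(2j)}(0)=0$ for all $j$. There are two cases.

\begin{itemize}
\item In the {\it fast case}, $U$ is spectrally unstable for Euler equations: for some $\alpha>0$ and $\Im c>0$ the Rayleigh equation
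\beq\label{Ray}
(U-c)(\psi''-\alpha^2\psi)=U''\psi,\qquad\psi(0)=0,
\eeq
has a nonzero solution in $H^2(\R_+)$. We then set $\eps=1$.

\item In the {\it slow case} there is no such solution. The instability comes from Tollmien Schlichting waves, with wave number of order $\nu^{1/4}$ and growth rate of order $\nu^{1/2}$ \cite{GGN,CWZ}. We then set $\eps=\nu^{1/4}$.
\end{itemize}

We recall the known nonlinear results, all in the scaling of \eqref{heat}, with $\theta>0$ arbitrarily small. The energy method of Grenier \cite{Gr} needs no force. It applies in the fast case and stops at the amplitude $\nu^{1/2}$. Grenier and Nguyen \cite{GN1} reach an amplitude of order one, for analytic profiles with a simple unstable eigenvalue, and their theorem involves a force of size $\nu^N$. For analytic monotone profiles in the slow case, under a spectral assumption, they obtain $\nu^{1/2+\theta}$ with such a force, and $\nu^{5/4}$ when the only force is the one which keeps the layer steady \cite{GN2}. Bifurcations near the neutral curve are studied in \cite{BGI}.

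The closest work is that of Bian and Grenier \cite{BG}. With a force of size $\nu^N$, they obtain the amplitude $\nu^{1/4+\theta}$ when $U'(0)\ne0$ and $U_+>0$, and the amplitude $\nu^\theta$ for smooth profiles in the fast case. This force cannot be removed by the usual energy estimate, which loses the exponential of a negative power of $\nu$ over the time of the instability. Our main result is the following.

\begin{theorem}\label{main}
Let $U$ be a compatible profile. There exist $\sigma,L_0>0$, depending only on $U$, with the following property. For all $N$ and $s$ there is $C_0$ such that, if $\nu$ is small enough and if $L=\infty$ or $L_0/\eps\le L\le\nu^{-N}$, then \eqref{NS} has a smooth solution $V^\nu$ in $\Omega_L$ with
\beq\label{m1}
V^\nu(0)=\bigl(U(y)+u_0(y)\bigr)e_1+w_0,\qquad \|u_0\|_{H^s(\R_+)}+\|w_0\|_{H^s(\Omega_L)}\le\nu^N,
\eeq
\beq\label{m2}
\|V^\nu(T^\nu)-U^\nu(T^\nu)e_1\|_{L^\infty}\ge\sigma\eps,\qquad T^\nu=C_0\,\eps^{-2}\log\nu^{-1}.
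\eeq
We can take $u_0=0$ if $L<\infty$. We can also take $u_0=0$ for $L=\infty$ if $U$ is the value at a positive time of the heat flow of a profile, for instance if $U={\rm erf}$.
\end{theorem}

Thus exact solutions always reach $\sigma\nu^{1/4}$, which is the order of magnitude predicted in \cite{BG2} for the slow case, and they reach $\sigma$ in the fast case. The profile may change sign, and $U'(0)$ or $U_+$ may vanish. If the perturbation is introduced after a delay which is short compared with the diffusion time $\nu^{-1}$, neither compatibility nor $u_0$ is needed. This covers $U=1-e^{-y}$.

\begin{theorem}\label{delay}
Let $U$ be any profile. With the same quantifiers and the same form of $T^\nu$ as in Theorem \ref{main}, there exist $0\le t^\nu\le\nu^{-1/20}\eps^{-2}$ and a smooth solution $U^\nu e_1+w$ of \eqref{NS} for $t\ge t^\nu$ such that
$$
\|w(t^\nu)\|_{H^s(\Omega_L)}\le\nu^N,\qquad\|w(t^\nu+T^\nu)\|_{L^\infty}\ge\sigma\eps .
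$$
\end{theorem}

In three dimensions the growth goes far beyond $\nu^{1/4}$, even for concave profiles.

\begin{theorem}\label{threeD}
Let $U$ be a compatible profile and let $\theta>0$. For all $N$ and $s$, and for $\nu$ small enough, there exist a time $T=o(\nu^{-1})$ and a smooth solution $V^\nu$ of \eqref{NS} in $\R^2\times\R_+$, periodic in the horizontal variables with periods depending on $\nu$, such that
$$
\|V^\nu(0)-Ue_1\|_{W^{s,\infty}}\le\nu^N,\qquad\|V^\nu(T)-U^\nu(T)e_1\|_{L^\infty}\ge\nu^\theta .
$$
\end{theorem}

We come to Prandtl's layers. The flow $u^P=U^1(t,y/\sqrt\nu)e_1$ solves both \eqref{NS} and Prandtl's equations. For analytic data Prandtl's expansion holds in short time, with a remainder $O(\sqrt\nu)$ \cite{SC}. Under Sobolev perturbations this fails for every shear layer, with no force.

\begin{theorem}\label{Prandtl}
Let $U$ be a compatible profile. For all $N$ and $s$, and for $\nu$ small enough, there exist a solution $u^\nu$ of \eqref{NS} in $\Omega_{2\pi}$ and a time $T$ such that $\|u^\nu(0)-u^P(0)\|_{H^s}\le\nu^N$ and
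$$
\begin{array}{lll}
\|u^\nu(T)-u^P(T)\|_{L^\infty}\ge\sigma, & T=O(\nu^{1/2}\log\nu^{-1}), & \text{in the fast case},\\[3pt]
\|u^\nu(T)-u^P(T)\|_{L^\infty}\ge\sigma\nu^{1/8}, & T=O(\nu^{1/4}\log\nu^{-1}), & \text{in the slow case}.
\end{array}
$$
\end{theorem}

We do not decide whether two dimensional perturbations saturate at $\nu^{1/4}$ in the slow case. We also leave aside the secondary instabilities and the nonparallel layers considered in \cite{BG}.

As in \cite{GN1}, we build the solution as a convergent superposition of growing exponentials $e^{\lambda t+i\alpha x}$. We keep $(\lambda,\alpha)$ in a convex cone, on which the Orr Sommerfeld operator has a uniformly bounded inverse away from its eigenvalues. Two more ingredients are needed.

First, we use a vertical coordinate which is transported by the flow. On the cone, the equations then lose no derivative, and no analyticity of $U$ is required. Such coordinates are classical for long waves \cite{Za,Br}. Lagrangian variables were used for Euler equations to construct unstable manifolds in \cite{LZ} and to propagate analyticity in one direction in \cite{CKV}.

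Second, we continue the diffusing layer to all negative times as a superposition of exponentials of the cone, with an error $\exp(-\nu^{-3}/C)$ on the useful time interval. An error of this size can be removed by an energy estimate.

Section 2 contains the linear analysis. Section 3 proves a general theorem for slow and fast instabilities together, from which the four theorems are deduced in Section 4.

\subsubsection*{Notations}

We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $\nu$ and of the frequency, and $f\approx g$ if $f\lesssim g\lesssim f$. The viscosity is always small, and $\|\cdot\|_p$ is the norm of $L^p(\R_+)$. By interpolation there is $\beta>0$ such that, with $\varrho(z)=e^{-\beta z}$, we have $|U^{(j)}|\le C_j\varrho^2$ for all $j\ge1$. We set $[f]=\|\varrho f\|_2$. The vertical variable is called $z$ in Section 2, and
$$
\nabla=(\partial_x,\partial_z),\qquad\nabla^\perp=(\partial_z,-\partial_x),\qquad\curl f=\partial_zf_1-\partial_xf_2 .
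$$
At the frequency $(\lambda,\alpha)$, $\partial_t$ and $\partial_x$ stand for $\lambda$ and $i\alpha$. We write $f\equiv g$ if $\curl(f-g)=0$, and we set $\hl=\lambda/\eps^2$, $\ha=\alpha/\eps$.

\section{Preliminaries}

\subsection{Orr Sommerfeld equations}

Let $\Re\lambda>0$, $D=\lambda+i\alpha U$ and $H=D-\nu\Delta$. For $\alpha\ne0$ we put $\lambda=-i\alpha c$ and $W=U-c$, so that $D=i\alpha W$. To a stream function $\psi$ with $\psi(0)=0$ we associate the vertical displacement $\eta$ and the field $q$ given by
\beq\label{q}
\eta=-\psi/W,\qquad q=q[\psi]=\nabla^\perp\psi+U'\eta\,e_1=-W\nabla^\perp\eta .
\eeq
The linear operator which will appear in Section 3 is
$$
\cL q=Hq+\nu(2U''\partial_z\eta+U'\Delta\eta)e_1=H\nabla^\perp\psi-(i\alpha U'\psi+\nu U'''\eta)e_1 .
$$
In it $\nabla^\perp\psi$ plays the role of Alinhac's good unknown \cite{Al}. Up to a small last term, its curl is the Orr Sommerfeld operator:
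\beq\label{OS}
\curl\cL q[\psi]=H\Delta\psi-i\alpha U''\psi-\nu(U'''\eta)'.
\eeq
We say that $q$ is {\it admissible} if $q(0)=0$ and $\nabla\cdot(q/D)=0$. For $\alpha\ne0$ this means that $q=q[\psi]$ with $\psi(0)=\psi'(0)=0$. For $\alpha=0$ it means that $q_2=0$ and $q_1(0)=0$, and we put $\eta=0$, $\cL q=Hq$. In both cases
\beq\label{kin}
D\eta=q_2,\qquad D\partial_z\eta=-\partial_xq_1 .
\eeq

Let now $\alpha>0$. The Dirichlet inverse of $\Delta$ is $\cG\omega=-\int G(\cdot,z')\omega(z')\,dz'$, with $G=(e^{-\alpha|z-z'|}-e^{-\alpha(z+z')})/2\alpha$. We have $(\cG\omega)'(0)=-\int e^{-\alpha z}\omega$ and
\beq\label{G0}
0\le G\le\min(z,z',\alpha^{-1}),\quad|\partial_{z'}G|+\alpha G\le2,\quad\int\bigl(|\partial_{z'}G|^2+\alpha^2G^2\bigr)dz'=G(z,z)\le z .
\eeq
The formula for $G$ and Hardy's inequality give, for $p=2,\infty$ and $j=0,1$,
\beq\label{G1}
\begin{gathered}
\|\nabla\cG\omega\|_2\lesssim\|z\omega\|_2,\qquad\|\nabla\cG\omega\|_\infty\lesssim\|\omega\|_1,\\
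\|\nabla^{j+2}\cG\omega\|_p\lesssim\|\nabla^j\omega\|_p,\qquad\|\nabla\cG\curl g\|_p\lesssim\|g\|_p .
\end{gathered}
\eeq

On the Hilbert space with norm $\|\varrho^{-1}\omega\|_2$ we define $\cK\omega=U''W^{-1}\cG\omega$. By \eqref{G0} this is a Hilbert Schmidt operator, with
\beq\label{K}
\|\cK\|_{HS}\lesssim\frac1{(1+\alpha)\inf|W|}=\frac{\alpha}{(1+\alpha)\inf|D|}.
\eeq
It is holomorphic in $c$ for $\Im c>0$, and continuous in $(c,\alpha)$ up to $\alpha=0$, where $G=\min(z,z')$. For $\alpha>0$, $I-\cK$ is invertible unless \eqref{Ray} has a nonzero solution. For $\alpha=0$ it is always invertible. Indeed, if $\omega=\cK\omega$ and $\psi=\cG\omega$, then $W\psi'-U'\psi$ is constant and vanishes at infinity. So $\psi$ is a multiple of $W$, and $\psi(0)=0$ gives $\psi=0$.

\subsection{Linear instability}

We first show that all degenerate profiles belong to the fast case.

\begin{lemma}\label{positive}
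In the slow case, after possibly changing $U$ into $-U$, we have $U'(0)>0$, $U_+>0$ and $U>0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
We choose the sign so that $U_+\ge0$, and so that $U$ takes a negative value if $U_+=0$. If the conclusion fails, then $\min U<U_+$ and the minimum is attained at a point $z_1\ge0$ where $U'(z_1)=0$. We show that $U$ is then unstable. Subtracting a constant from $U$ and $c$, we may assume that $\min U=0$.

Fix $\ell>z_1$ such that $U\ge U_+/2$ on $[\ell,\infty)$. On $\Pi=\mathbb C\setminus(-\infty,0]$ let $\Phi(\tau)=\int_0^\ell(U+\tau)^{-2}dz$. Since $U\lesssim(z-z_1)^2$, we have $\Phi(\tau)\gtrsim\tau^{-3/2}$ for small $\tau>0$. Hence there are $\tau_n\downarrow0$ with $-\tau_n\Phi'(\tau_n)\ge\frac54\Phi(\tau_n)$. Locally uniformly in $\zeta\in\Pi$ we have $|U+\tau_n\zeta|\gtrsim U+\tau_n$. A subsequence of $\Phi(\tau_n\zeta)/\Phi(\tau_n)$ therefore converges to a function $\Psi$, holomorphic on $\Pi$, with $\Psi(1)=1$ and $|\Psi'(1)|\ge5/4$. By the Schwarz lemma $\Psi$ does not map $\Pi$ into $\Pi$. Being open, it takes a value $-d<0$, at a point which is not real since $\Psi\ge0$ on $(0,\infty)$.

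Take $\alpha=(dU_+^2\Phi(\tau_n))^{-1}\to0$ and $c=-\tau_n\zeta$. For $\eta=-\psi/W$, Rayleigh's equation reads $(W^2\eta')'=\alpha^2W^2\eta$. On $[\ell,\infty)$ it has the solution $\eta=e^{-\alpha(z-\ell)}\xi$, where
$$
W^2\xi'(z)=-\alpha\int_z^\infty e^{-2\alpha(z'-z)}(W^2)'\xi\,dz',\qquad\xi(\infty)=1 .
$$
Iteration gives $\xi=1+O(\alpha)$, holomorphic in $\zeta$, and $W^2\eta'(\ell)=-\alpha(U_+-c)^2+O(\alpha^2)$. On $[0,\ell]$ we have $\alpha\int|W|^{-2}\lesssim1$, and $W^2\eta'$ varies by $O(\alpha^2\sup|\eta|)$. Thus $\eta$ is bounded there, and
$$
\eta(0)=1+\alpha(U_+-c)^2\Phi(\tau_n\zeta)+O(\alpha)\longrightarrow1+\Psi(\zeta)/d .
$$
By Hurwitz's theorem $\eta(0)$ vanishes at a nonreal $\zeta$ when $n$ is large. Up to conjugation, this is an unstable mode.
\end{proof}

In the slow case, a reflection in $x$ and a fixed change of units allow us to assume from now on that
$$
U'(0)=U_+=1,\qquad U\approx\min(z,1).
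$$

We now define a dispersion function $\cD(\hl,\ha)$ for $\Re\hl>0$ and $\ha>0$. It is independent of $\nu$, continuous, and holomorphic in $\hl$. In the fast case it is the regularized determinant $\cD=\det_2(I-\cK)$. Its zeros are the unstable modes of \eqref{Ray}, and Carleman's inequality \cite[XI.6]{DS} states that
\beq\label{Carleman}
\|(I-\cK)^{-1}\|\le|\cD|^{-1}\exp\bigl((1+\|\cK\|_{HS}^2)/2\bigr).
\eeq
In the slow case we use the classical lower branch relation \cite{Sm}. Let $\gamma=e^{i\pi/6}\ha^{1/3}$, $\zeta=\hl/\gamma^2$ and $\mathcal I(\zeta)=\int_\zeta^{\infty}\Ai$, and put
$$
\cD=\gamma^2\,\frac{\Ai'(\zeta)}{\mathcal I(\zeta)}-i\ha^2 .
$$
Here $\zeta$ lies in the half plane $-5\pi/6\le\arg\zeta\le\pi/6$. We use three known facts about this closed half plane. The function $\Ai$ has no zero in it. Neither has $\mathcal I$, by a theorem of Wasow \cite{Wa} (see also \cite{CLWZ}). Finally, the asymptotic expansions of $\Ai'$ and $\mathcal I$ \cite[Chapter 9]{NIST} give
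\beq\label{Airy}
\Ai'(\zeta)/\mathcal I(\zeta)=-\zeta-\zeta^{-1/2}+O(|\zeta|^{-2})\qquad\text{as }\zeta\to\infty .
\eeq

\begin{lemma}\label{roots}
In both cases there exist $\Lambda>0$, an integer $k\ge1$, a compact interval $I_0\subset(0,\infty)$ of positive length and a bounded Borel function $\lambda_*$ on $I_0$ such that:

(i) $\cD$ has no zero with $\Re\hl>\Lambda$;

(ii) $\cD(\lambda_*(\ha),\ha)=0$ and $\Re\lambda_*(\ha)\ge3\Lambda/4$ for $\ha\in I_0$;

(iii) $|\cD(\hl,\ha)|\gtrsim(\Re\hl-\Re\lambda_*(\ha))^k$ if $\ha\in I_0$, $\Re\hl\ge\Re\lambda_*(\ha)$ and $\hl$ stays in a bounded set.
\end{lemma}

\begin{proof}
We claim that $\cD$ has zeros, that $\Re\hl$ is bounded on them, and that $\hl$ is bounded on them when $\ha$ is. In the fast case this follows from the definition and from \eqref{K}. In the slow case, \eqref{Airy} shows that a zero satisfies
$$
|\hl+i\ha^2|\lesssim\ha^{2/3}(1+|\zeta|)^{-1/2}.
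$$
For large $\ha$ this forces $|\zeta|\approx\ha^{4/3}$. Hence $|\hl+i\ha^2|\lesssim1$ for all zeros. Moreover \eqref{Airy} gives $\cD(\tau-i\ha^2,\ha)\to e^{-i\pi/4}-\tau$ as $\ha\to\infty$, locally uniformly in $\Re\tau>0$. So zeros exist.

Let $\Lambda$ be the supremum of $\Re\hl$ over all zeros. By Hurwitz's theorem there is an interval $I_0$ such that each $\ha\in I_0$ has a zero with $\Re\hl>3\Lambda/4$. The zeros with $\ha\in I_0$ and $\Re\hl\ge\Lambda/2$ form a compact set. Let $\lambda_*(\ha)$ be the largest zero for the lexicographic order of $(\Re\hl,\Im\hl)$, which is a Borel choice. Near each point of this compact set, $\cD$ is the product of a nonvanishing continuous function and of a monic polynomial in $\hl$ whose roots are zeros of $\cD$. A finite covering bounds the degrees by some $k$, and (iii) follows.
\end{proof}

\subsection{Functional spaces}

Let $K$ be a large constant, depending only on $U$, which is fixed in Section \ref{past}. We work in the convex cone
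$$
\Gamma=\{(\lambda,\alpha):\ \Re\lambda>0,\ |\lambda|+\eps|\alpha|\le K\Re\lambda\},
$$
and we put $\Gamma_0=\Gamma\cap\{\Re\hl\ge\Lambda/2\}$. For $K$ large, $\Gamma_0$ contains all the points $(\eps^2\lambda_*(\ha),\eps\ha)$, $\ha\in I_0$. Let $\delta=(\nu/\Re\lambda)^{1/2}$. On $\Gamma_0$ we have $\delta\lesssim\nu^{1/4}\le\eps$, and $\delta\lesssim\nu^{1/2}$ in the fast case. If moreover $\alpha>0$, then
\beq\label{cone}
\Im c\gtrsim|c|\gtrsim\eps,\qquad|W|\approx|c|+|U|,\qquad|U'/W|\lesssim1/z .
\eeq

At a frequency of $\Gamma$ we set
$$
|f|_\lambda=\|f\|_2+\|f\|_\infty\quad\text{(fast case)},\qquad|f|_\lambda=\delta^{-1/2}\|f\|_2\quad\text{(slow case)},
$$
$$
\|f\|_E=|f|_\lambda+\delta|\nabla f|_\lambda+\delta^2|\nabla^2f|_\lambda,\qquad\|f\|_F=|f|_\lambda/\Re\lambda .
$$
In the fast case, the functions measured in $L^\infty$ are required to be continuous and to vanish at infinity. The spaces $E$ and $F$ are thus separable, and only their norms depend on the frequency. By Sobolev's inequality and by the definition of $\Gamma$,
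\beq\label{lin}
\|f\|_\infty+\delta\|\nabla f\|_\infty+\|\partial_tf\|_F+\eps\|\partial_xf\|_F+\nu\|\nabla^2f\|_F\lesssim\|f\|_E .
\eeq
On $\Gamma_0$ we also have, for admissible $q$,
\beq\label{eta}
\nu\|f\|_F+\nu\|\nabla f\|_F\lesssim\eps\|f\|_E,\qquad
\eps^2\|\eta\|_E+\eps\|\nabla\eta\|_E+\|U\nabla\eta\|_E\lesssim\|q\|_E .
\eeq
Indeed $\delta\lesssim\eps$, and by \eqref{cone} the derivatives of order $j$ of $\eps^2/D$, $\eps/W$ and $U/W$ are $O(\eps^{-j})$. Note that $\nabla\eta$ is as regular as $q$.

\begin{lemma}\label{product}
Let $f_1,f_2$ be attached to two frequencies of $\Gamma$, and their product to the sum of these frequencies. Then
$$
\|f_1f_2\|_E+\nu\|\nabla f_1\otimes\nabla f_2\|_F\lesssim\|f_1\|_E\|f_2\|_E,\qquad\|f_1f_2\|_F\lesssim\|f_1\|_E\|f_2\|_F .
$$
\end{lemma}

\begin{proof}
The norm $\nu\|\cdot\|_F=\delta^2|\cdot|_\lambda$ decreases when $\Re\lambda$ increases. Bounding $f_1$ in $L^\infty$ gives the second inequality. For the first one, assume that $\Re\lambda_1\ge\Re\lambda_2$, so that $\delta\approx\delta_1\le\delta_2$, and apply Leibniz's rule. The term $f_1\nabla^2f_2$ is covered by the second inequality. In all other terms we bound $f_2$ or $\nabla f_2$ in $L^\infty$ by \eqref{lin}.
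\end{proof}

Our unknowns are superpositions
\beq\label{rep}
f(t,x,z)=\int e^{\lambda t+i\alpha x}\hat f(\lambda,\alpha,z)\,d\mathfrak m(\lambda,\alpha),\qquad t\le0,
\eeq
where $\mathfrak m$ is a finite positive Borel measure and $\hat f$ is Borel. We compute with the vector measures $\hat f\,d\mathfrak m$ themselves, so that uniqueness of the representation is not needed. They are taken invariant under $(\lambda,\alpha,\hat f)\mapsto(\bar\lambda,-\alpha,\bar{\hat f})$, which makes $f$ real.

Let $\mathfrak m_f$ be the image of $\|\hat f\|_E\,d\mathfrak m$ under $(\lambda,\alpha)\mapsto\alpha$. The space $\EE$ consists of the measures carried by $\Gamma_0$ for which the following norm is finite.
\begin{itemize}
\item If $L<\infty$, $\mathfrak m_f$ must be carried by $(2\pi/L)\mathbb Z$, and $\|f\|_\EE$ is its mass.
\item If $L=\infty$, $\mathfrak m_f$ must have a density, and $\|f\|_\EE=\|\mathfrak m_f\|_{L^1}+\eps^{1/2}\|\mathfrak m_f\|_{L^2}$.
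\end{itemize}
The space $\EE_0$ consists of the measures carried by $\Gamma\cap\{\alpha=0\}$, normed by the mass of $\mathfrak m_f$. The spaces $\FF$ and $\FF_0$ are defined in the same way from $F$. All are complete, since countably many measures can be written with the same $\mathfrak m$.

Products of functions correspond to convolutions of measures, and $\Gamma_0+\Gamma\subset\Gamma_0$. Lemma \ref{product} gives $\mathfrak m_{f_1f_2}\lesssim\mathfrak m_{f_1}*\mathfrak m_{f_2}$. By Young's inequality, Lemma \ref{product} therefore holds with $\EE,\FF$ in place of $E,F$, also when one factor belongs to $\EE_0$ or $\FF_0$. The bounds between $E$ and $F$ in \eqref{lin} and \eqref{eta} carry over as well.

For $t\le0$ we have $\|f(t)\|_{L^\infty}\lesssim\|f\|_\EE$, and likewise for $\EE_0$. For $t\le-1$ the factor $e^{\lambda t}$ absorbs all powers of $\lambda$ and $\alpha$. By Plancherel's theorem, for $j\le2$ and all $l,m$,
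\beq\label{decay}
\|\partial_t^l\partial_x^m\partial_z^jf(t)\|_{L^2(\Omega_L)}\le\nu^{-C}e^{\Lambda\eps^2t/2}\|f\|_\EE,\qquad t\le-1,
\eeq
with $C$ depending on $l$, $m$ and $N$. The same bound holds in $L^\infty$ for $j\le1$, and in $L^2$ for $f\in\FF$ and $j=0$.

\subsection{Inverse of the Orr Sommerfeld operator}

We use one step of the Rayleigh--Airy iteration introduced in \cite{GGN}, and then add a boundary layer. In the next three lemmas $(\lambda,\alpha)\in\Gamma_0$ and $\alpha>0$. We put
$$
\mu=(\alpha^2+\delta^{-2})^{1/2},\qquad c_1=\min(|c|,1).
$$

\subsubsection{The Airy part}

Let $H^{-1}$ be the Dirichlet inverse of $H$. Since $\Re D+\nu\alpha^2=\nu\mu^2$, Kato's inequality and the maximum principle give
\beq\label{Kato}
|H^{-1}f|\le\nu^{-1}(\mu^2-\partial_z^2)^{-1}|f| .
\eeq
Let $Q=|D|+\nu\alpha^2\ge\nu\mu^2$. For $\varphi=1$, $\varrho^{-1}$ or $\varrho^{-1}|W|$, we also have
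\beq\label{weight}
\|\varphi\,Q\,H^{-1}f\|_2\lesssim\|\varphi f\|_2 .
\eeq
To see this, note that $\Re(e^{-i\beta_0}D)\gtrsim|D|$, with $\beta_0=0$ in the fast case and with a small fixed $\beta_0>0$ in the slow case, where $U\ge0$. In the fast case $|W|\approx|c|$. In the slow case $|W|\approx U+|c|+C_2\eps$ for any fixed $C_2$, and $\mu\gtrsim1/\eps$. Taking $C_2$ large, we find a weight $\tilde\varphi\approx\varphi Q^{1/2}$ such that $|\tilde\varphi'|/(\mu\tilde\varphi)$ is as small as we wish. We multiply $Hu=f$ by $e^{-i\beta_0}\tilde\varphi^2\bar u$ and take the real part of the integral, first truncating $\tilde\varphi$ at a large level. The term $2\nu\int\tilde\varphi|\tilde\varphi'||u||u'|$ is absorbed, and we get $\|\tilde\varphi Q^{1/2}u\|_2\lesssim\|\tilde\varphi Q^{-1/2}f\|_2$. This is \eqref{weight}.

In the fast case $Q\approx\nu\mu^2$. Hence \eqref{Kato} and \eqref{weight} give $|QH^{-1}f|_\lambda\lesssim|f|_\lambda$ in both cases. The equation then bounds the second derivative, and by interpolation
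\beq\label{Hinv}
\|H^{-1}f\|_E\lesssim\|f\|_F .
\eeq

\begin{lemma}\label{airy}
For every vector field $f\in F$ there is $\psi^0$, linear in $f$, with $\psi^0(0)=0$, $H\Delta\psi^0=\curl f$ and
$$
\|\nabla\psi^0\|_E\lesssim\|f\|_F,\qquad[\psi^0]\lesssim c_1^{1/2}\|f\|_2/\Re\lambda .
$$
\end{lemma}

\begin{proof}
Let $g=H^{-1}f$, $\tilde\omega=H^{-1}(i\alpha U'g_1)$ and $\psi^0=\cG(\curl g+\tilde\omega)$. The equation holds since $\curl Hg=H\curl g+i\alpha U'g_1$. By \eqref{Hinv} and \eqref{weight},
$$
\eps\|\tilde\omega\|_E\lesssim\|g\|_E\lesssim\|f\|_F,\qquad\|\varrho^{-1}W\tilde\omega\|_2\lesssim\|g\|_2\lesssim\|f\|_2/\Re\lambda,
$$
$$
\|\varrho^{-1}W^2\tilde\omega\|_2\lesssim\|Wg\|_2\lesssim\|f\|_2/\alpha .
$$
We have $\varrho^{-1}|W|\gtrsim z$, and $|W|\gtrsim1$ in the fast case. So \eqref{G1} gives the first bound, as well as $[\psi^0]\lesssim\|\nabla\psi^0\|_2\lesssim\|g\|_2$. This proves the second bound, except in the slow case with $|c|\le1$. There we integrate by parts in $\cG\curl g$ and use \eqref{G0}:
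$$
|\psi^0(z)|\le\Bigl\|\frac{|\partial_{z'}G|+\alpha G}{W}\Bigr\|_2\|Wg\|_2+\Bigl\|\frac{\varrho\,G}{W^2}\Bigr\|_2\|\varrho^{-1}W^2\tilde\omega\|_2\lesssim\Bigl(\frac1{|c|}+z\Bigr)^{1/2}\frac{\|f\|_2}\alpha .
$$
Since $1/\alpha=|c|/|\lambda|$, the lemma follows.
\end{proof}

\subsubsection{The Rayleigh part}

In the fast case we assume that $\cD\ne0$, and we put $\kappa=1+\|(I-\cK)^{-1}\|$ and $\vartheta=1$. In the slow case $I-\cK$ is always invertible, and we put $\kappa=1$ and $\vartheta=\delta^{-1/2}$.

\begin{lemma}\label{rayleigh}
Let $\psi^0(0)=0$ and $\nabla\psi^0\in E$. Define $\omega^1=(I-\cK)^{-1}(U''\psi^0/W)$, $\psi^1=\cG\omega^1$ and $\psi=\psi^0+\psi^1$. Then
\beq\label{R1}
\|q[\psi]\|_E\lesssim\|\nabla\psi^0\|_E+\kappa\vartheta c_1^{-1/2}[\psi^0],\qquad\|\omega^1\|_1+\|\omega^1\|_2\lesssim\kappa c_1^{-1}[\psi^0],
\eeq
\beq\label{R2}
\curl\bigl(\cL q[\psi]-f^{err}\bigr)=H\Delta\psi^0,\qquad\text{with}\quad\|f^{err}\|_F\lesssim\delta\|q[\psi]\|_E .
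\eeq
\end{lemma}

\begin{proof}
Let $q$ and $\eta$ be associated with $\psi$. By construction $\omega^1=U''\psi/W=-U''\eta$. Thus \eqref{OS} gives \eqref{R2}, with $f^{err}=\nu U''\nabla^\perp\eta=-\nu U''q/W$.

From $\eta(0)=0$ and \eqref{q} we get
$$
|\varrho\eta|_\lambda\lesssim|\nabla\eta|_\lambda\lesssim\eps^{-1}|q|_\lambda,\qquad|\nabla^2\eta|_\lambda\lesssim\eps^{-1}|\nabla q|_\lambda+\eps^{-2}|q|_\lambda .
$$
We differentiate $q=\nabla^\perp\psi^0-\nabla^\perp\cG(U''\eta)+U'\eta e_1$ once, then twice, and use \eqref{G1} and $\delta\lesssim\eps$. This gives $\|q\|_E\lesssim\|\nabla\psi^0\|_E+|q|_\lambda$. By \eqref{cone} and Hardy's inequality, $|q[\phi]|_\lambda\lesssim|\nabla\phi|_\lambda$ whenever $\phi(0)=0$. It remains to bound $|q[\psi^1]|_\lambda$ and $\omega^1$.

In the fast case $\|\varrho^{-1}\omega^1\|_2\lesssim\kappa[\psi^0]$, and \eqref{G1} concludes. The same argument applies in the slow case if $|c|\ge c_0$, for any fixed $c_0>0$. Indeed $(I-\cK)^{-1}$ is then bounded, by \eqref{K} and by continuity up to $\alpha=0$.

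Consider the slow case with $|c|\le c_0$. The function $\chi=\psi^1/U$ belongs to $H^1$ and solves
\beq\label{chi}
(U^2\chi')'-\alpha^2U^2\chi=\frac{UU''}W(\psi^0+c\chi),\qquad U^2\chi'|_{z=0}=0 .
\eeq
Let $X=\|U\nabla\chi\|_2$ and $A=\chi(1)$. Hardy's inequality gives $[\chi-A]\lesssim X$. We have $|U/W|\lesssim1$ and $[U/W-1]=[c/W]\lesssim|c|^{1/2}$, so that $\int UU''/W=-1+O(|c|^{1/2})$. Multiplying \eqref{chi} by $\bar\chi$, we obtain
$$
\bigl|X^2-c|A|^2\bigr|\lesssim|c|^{1/2}\bigl(X^2+|c||A|^2\bigr)+[\psi^0](X+|A|).
$$
Since $\Im c\gtrsim|c|$, the left side is $\gtrsim X^2+|c||A|^2$. For $c_0$ small we deduce
\beq\label{XA}
X+|c|^{1/2}|A|\lesssim|c|^{-1/2}[\psi^0].
\eeq
Now $q[\psi^1]=U\nabla^\perp\chi-cU'W^{-1}\chi e_1$ has $L^2$ norm $\lesssim X+|c|^{1/2}|A|$, and $\omega^1=U''(\psi^0+U\chi)/W$. This proves \eqref{R1}.
\end{proof}

\subsubsection{The boundary layer}

Let $B=\|e^{-\mu z}\|_E\approx(\delta\mu)^2|e^{-\mu z}|_\lambda\gtrsim1$. Using $|f(0)|^2\le2\|f\|_2\|f'\|_2$ in the slow case, we have in both cases
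\beq\label{trace}
B\,|f(0)|\lesssim\|f\|_E .
\eeq
Let $\mu_c=(\alpha^2+\lambda/\nu)^{1/2}$, so that $\mu\le\Re\mu_c\le|\mu_c|\lesssim\mu$. The function
$$
\omega^b=\mu_ce^{-\mu_cz}-H^{-1}\bigl(i\alpha U\mu_ce^{-\mu_cz}\bigr)
$$
solves $H\omega^b=0$. The argument of $H^{-1}$ is $O(\alpha e^{-\mu z/2})$, and $\alpha/\nu\mu^2\lesssim|c|^{-1}\lesssim\mu$. By \eqref{Kato}, and by the equation for the derivative,
\beq\label{omb}
|\omega^b-\mu_ce^{-\mu_cz}|\lesssim|c|^{-1}e^{-\mu z/2},\qquad|\omega^b|\lesssim\mu e^{-\mu z/2},\qquad|\partial_z\omega^b|\lesssim\mu^2e^{-\mu z/4}.
\eeq
Let $\psi^b$ be the function $\psi$ of Lemma \ref{rayleigh} for $\psi^0=\cG\omega^b$, and let $\cE=\partial_z\psi^b(0)$.

\begin{lemma}\label{layer}
Assume that $\kappa\le\nu^{-1/4}$. Then $\|q[\psi^b]\|_E\lesssim B$, $\cL q[\psi^b]\equiv f^b$ with $\|f^b\|_F\lesssim\delta B$, and
\beq\label{E1}
|\cE|\ge1/2-C\kappa\delta/c_1 .
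\eeq
In the slow case, if $(\hl,\ha)$ stays in a compact subset of $\{\Re\hl>0,\ \ha>0\}$, then
\beq\label{E2}
\cE=a_0\cD(\hl,\ha)+O(\nu^{1/8}),\qquad\text{with}\quad|a_0|\approx1 .
\eeq
\end{lemma}

\begin{proof}
By \eqref{G0}, \eqref{G1} and \eqref{omb}, $\|\nabla\psi^0\|_E\lesssim B$ and $|\psi^0|\lesssim1/\mu\le\delta$. The first two claims follow from Lemma \ref{rayleigh}. Moreover
$$
\cE=-\int e^{-\alpha z}(\omega^b+\omega^1)=-\frac{\mu_c}{\mu_c+\alpha}+O(\kappa\delta/c_1),
$$
which gives \eqref{E1} since $|\mu_c|\ge\alpha$.

In the situation of \eqref{E2}, the quantities $\alpha$, $|c|$, $|c-\alpha|$, $\delta$ and $1/\mu$ are all $\approx\eps$. Let $m_j=\int z^j\omega^b$. Since $|G-z'|\le z'1_{z'>z}+\alpha zz'$, we have $[\psi^0+m_1]\lesssim\eps^{3/2}$. By \eqref{XA}, $|A|\lesssim1$ and $[\chi-A]\lesssim\eps^{1/2}$. We integrate \eqref{chi} against $e^{-\alpha z}$. The left side gives
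$$
-\alpha\int(U^2)'\chi e^{-\alpha z}=-\alpha A+O(\eps^{3/2}),
$$
and the right side gives $m_1-cA+O(\eps^{3/2})$. Also $-\int e^{-\alpha z}\omega^1=A+O(\eps^{1/2})$. Therefore
\beq\label{E3}
\cE=-m_0+\frac{m_1}{c-\alpha}+O(\eps^{1/2}).
\eeq

Let $\cA(Y)=\Ai(\zeta+\gamma Y)$. It solves $\cA''=i\ha(Y-c/\eps)\cA$ and decays faster than any exponential. The function $\mu_c\cA(z/\eps)/\cA(0)$ equals $\omega^b$ at $z=0$, and its image by $H$ is $O(\eps^2e^{-\mu z/2})$. By \eqref{Kato} it differs from $\omega^b$ by $O(e^{-\mu z/2})$. We insert this in \eqref{E3}, and use $i\ha\int(Y-c/\eps)\cA=-\cA'(0)$ and $\int\cA=\mathcal I(\zeta)/\gamma$. We find \eqref{E2}, with
$$
a_0=\frac{\eps\mu_c\,\mathcal I(\zeta)}{\gamma\Ai(\zeta)\,(\hl+i\ha^2)} .
$$
\end{proof}

\subsubsection{The inverse and the growing mode}

\begin{proposition}\label{inverse}
There is a compact set $\mathcal C\subset\{\Re\hl>0,\ \ha>0\}$, independent of $\nu$, with the following property. For $(\lambda,\alpha)\in\Gamma_0$ with $\alpha\ge0$, put $R=1+|\cD(\hl,\ha)|^{-1}$ if $(\hl,\ha)\in\mathcal C$, and $R=1$ otherwise. If $R\le\nu^{-1/10}$, there is a linear operator $S$, strongly Borel in $(\lambda,\alpha)$, such that for all $f\in F$
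$$
Sf\text{ is admissible},\qquad\cL Sf\equiv f,\qquad\|Sf\|_E\lesssim R\|f\|_F .
$$
\end{proposition}

For $\alpha<0$ we define $S$ by conjugation.

\begin{proof}
If $\alpha=0$ we take $Sf=(H^{-1}f_1,0)$. Let $\alpha>0$. We first choose $\mathcal C$ so that $\kappa(1+|\cE|^{-1})\lesssim R$.

In the fast case, \eqref{K} shows that $\|\cK\|_{HS}$ is bounded on $\Gamma_0$, and is less than $1/2$ when $\alpha$ is small or $\Re\lambda$ is large. We let $\mathcal C$ contain the other frequencies. Then $\kappa\lesssim R$ by \eqref{Carleman}, and $|\cE|\ge1/4$ by \eqref{E1}.

In the slow case, \eqref{E1} gives $|\cE|\ge1/4$ unless $|c|\lesssim\delta$. As $|c|\gtrsim\eps\gtrsim\delta$, the remaining frequencies satisfy $|\hl|\approx\Re\hl\approx\ha\approx1$, and we let $\mathcal C$ contain them. On $\mathcal C$ we have $|\cD|\ge\nu^{1/10}$, so that $|\cE|\gtrsim|\cD|$ by \eqref{E2}.

Given $f$, let $\psi$ be obtained from Lemmas \ref{airy} and \ref{rayleigh}. Then $\|q[\psi]\|_E\lesssim\kappa\|f\|_F$. The field
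$$
S_0f=q\bigl[\psi-\psi'(0)\,\psi^b/\cE\bigr]
$$
is admissible. Since $\psi'(0)=q_1[\psi](0)$, \eqref{trace} and Lemma \ref{layer} give $\|S_0f\|_E\lesssim R\|f\|_F$. With \eqref{R2}, they also give $\cL S_0f\equiv f+S_1f$, where $S_1$ is linear and has norm $\lesssim\delta R=o(1)$ on $F$. We take $S=S_0(I+S_1)^{-1}$. Every step is strongly continuous in the frequency for $\alpha>0$.
\end{proof}

\begin{lemma}\label{mode}
There is $z_0>0$ such that the following holds at the frequencies $(\eps^2\lambda_*(\ha),\eps\ha)$, $\ha\in I_0$. There is $\psi_{\ha}$, Borel in $\ha$, such that $q[\psi_{\ha}]$ is admissible and
$$
\|q[\psi_{\ha}]\|_E\lesssim1,\qquad\cL q[\psi_{\ha}]\equiv f_{\ha},\qquad\|f_{\ha}\|_F\lesssim\nu^{1/8}.
$$
On $[z_0\eps,2z_0\eps]$ we have $\Re\psi_{\ha}'\ge z_0/2$ and $|\psi_{\ha}'|+\eps|\psi_{\ha}''|\lesssim1$.
\end{lemma}

\begin{proof}
At these frequencies $B\approx1$. In the slow case we take
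$$
\psi_{\ha}=\bigl(\psi^b-\cE ze^{-z/\eps}\bigr)/(\eps\mu_c).
$$
Here $\cE=O(\nu^{1/8})$ by \eqref{E2}, while $q[ze^{-z/\eps}]$ is bounded in $E$ and its image by $\cL$ is bounded in $F$. This gives the first bounds. We integrate $\partial_z^2\psi^b=\omega^b+\omega^1+\alpha^2\psi^b$, using \eqref{omb}, $\omega^b(0)=\mu_c$ and $\|\omega^1\|_2\lesssim1$. For $z\le\eps$ we get $\psi_{\ha}'=z/\eps+O(z^2/\eps^2)+o(1)$.

In the fast case let $\phi$ be the solution of \eqref{Ray} with $\phi'(0)=1$. The frequency stays in a compact set of zeros of $\cD$, so $\phi$ is bounded in every $H^j$. With $\psi^0=\cG\omega^b$ we take $\psi_{\ha}=\phi-\psi^0/\partial_z\psi^0(0)$. By \eqref{omb}, $\partial_z\psi^0(0)=-1+O(\delta)$, $\psi^0=O(\delta)$, and $\partial_z\psi^0=O(\delta)$ for $z\ge z_0$. We have $\cL q[\phi]\equiv-\nu U''q[\phi]/W$, and by \eqref{OS}
$$
\cL q[\psi^0]\equiv\Bigl(i\alpha\int_z^\infty U''\psi^0+\nu U'''\psi^0/W\Bigr)e_1 .
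$$
Both right hand sides are $O(\nu^{1/2})$ in $F$. For $z\ge z_0$ we have $\psi_{\ha}'=1+O(z)+o(1)$.

In both cases the lower bound holds for $z_0$ small. The last upper bound follows from $\psi'=q_1-U'\eta$, $\eta(0)=0$, \eqref{lin} and \eqref{eta}.
\end{proof}

\section{``Slow'' and ``fast'' instabilities}

With $k$ as in Lemma \ref{roots}, we set
$$
a=\frac1{40(k+1)},\qquad M=\nu^{-a},\qquad T=M\eps^{-2},\qquad t_0=M^3\eps^{-2}.
$$
A quantity is called {\it negligible} if it is $O(\exp(-\nu^{-3}/C))$ for some $C$.

\begin{theorem}\label{general}
Let $U$ be a profile. Let $\bar U$ solve the heat equation of \eqref{heat}, with an initial value which may depend on $\nu$, vanishes at $y=0$, and satisfies
\beq\label{close}
\|\bar U(0)-U\|_{H^3}\le C_1\nu t_0 .
\eeq
There exist $\sigma,L_0>0$, depending only on $U$, and for all $N,s$ a constant $C_0$, such that the following holds for $\nu$ small and $L$ as in Theorem \ref{main}. Let $T^\nu=C_0\eps^{-2}\log\nu^{-1}$ and $t^\nu=t_0-1-T^\nu$. Then \eqref{NS} has a smooth solution $\bar Ue_1+w$ for $t\ge t^\nu$, with
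$$
\|w(t^\nu)\|_{H^s(\Omega_L)}\le\nu^N,\qquad\|w(t^\nu+T^\nu)\|_{L^\infty}\ge2\sigma\eps .
$$
The constant $C_1$ only affects how small $\nu$ must be.
\end{theorem}

In the proof we move the origin of time to $t_0$, so that the shear flow is $\bar U(t_0+t)e_1$.

\subsection{Navier Stokes equations in transported coordinates}

Let $q\in\EE$ be admissible at each frequency, and let $b(t,z)\in\EE_0$ vanish at $z=0$. Assume that both have norm at most $\sigma_1\eps$, where $\sigma_1$ is a small constant. By \eqref{eta}, $\nabla\eta$ is small in $\EE$, hence in $L^\infty$. As $\eta$ vanishes at $z=0$, the relation
$$
y=z+\eta(t,x,z)
$$
defines a change of variables in $\Omega_L$. Put
$$
J=1+\partial_z\eta,\qquad g=\nabla\eta/J,\qquad r=(b+q_1)/J,\qquad n=-r\nabla^\perp\eta .
$$
The gradient in $(x,y)$ becomes $\nabla^\eta=\nabla-g\partial_z$, and the Laplacian becomes
$$
\Delta^\eta=\Delta-2g\cdot\nabla\partial_z+|g|^2\partial_z^2-(\nabla\cdot g-g\cdot\partial_zg)\partial_z .
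$$
We define a velocity field by $V^{app}(t,x,z+\eta)=u(t,x,z)$, where
\beq\label{u}
u=(U+r,\ q_2+r\partial_x\eta)=(U+b)e_1+q+n .
\eeq
Here $U$ is evaluated at $z$. This field vanishes on the wall. With $D=\partial_t+U\partial_x$, \eqref{kin} gives
$$
u_2=\partial_t\eta+u_1\partial_x\eta,\qquad J\,\nabla^\eta\cdot u=\partial_tJ+\partial_x(Ju_1)=D\partial_z\eta+\partial_xq_1=0 .
$$
So $V^{app}$ is divergence free, and its material derivative is $D+r\partial_x$, which contains no $z$ derivative. Let
$$
P=(D+r\partial_x)u-\nu\Delta^\eta u .
$$
An identity $P+P_2\nabla\eta+\nabla p=f$ is equivalent to $P+\nabla^\eta p=f-f_2g$. It says that $V^{app}$ solves Navier Stokes equations with the force $f-f_2g$.

We have $\Delta^\eta U=U''-2U''\partial_z\eta-U'\Delta\eta+\mathcal R$, where
$$
\mathcal R=U''\bigl(|g|^2+2g_2\partial_z\eta\bigr)+U'\bigl(\nabla\cdot(g\,\partial_z\eta)+g\cdot\partial_zg\bigr).
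$$
Inserting \eqref{u} in $P$, we get
\beq\label{NSq}
P+P_2\nabla\eta=f^0e_1+\cL q+\cN,\qquad f^0=(\partial_t-\nu\partial_z^2)(U+b),
\eeq
$$
\cN=(D-\nu\Delta)n+r\partial_x(q+n)-\nu(\Delta^\eta-\Delta)(be_1+q+n)-\nu\mathcal Re_1+P_2\nabla\eta .
$$

\begin{lemma}\label{nonlinear}
We have $\cN=\cN_1q+\cN_2(q)$, where both parts are convergent series of multilinear terms in $(b,q)$. Each term of $\cN_1q$ has one factor $q$ and at least one factor $b$. Each term of $\cN_2$ has at least two factors $q$. For $q,q'$ as above,
$$
\|\cN_1q\|_\FF\lesssim\eps^{-1}\|b\|_{\EE_0}\|q\|_\EE,\qquad
\|\cN_2(q)-\cN_2(q')\|_\FF\lesssim\eps^{-1}\bigl(\|q\|_\EE+\|q'\|_\EE\bigr)\|q-q'\|_\EE .
$$
\end{lemma}

\begin{proof}
We expand $1/J$ in powers of $\partial_z\eta$. Every term of $\cN$ has degree at least two in $(b,q)$ and contains $q$. It suffices to show that the multilinear part of degree $j$ has norm at most $C^j\eps^{1-j}$, with values in $\FF$.

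Say that a series has {\it order} $m$ if its part of degree $j$ has norm at most $C^j\eps^{m-j}$. Orders add in the products of Lemma \ref{product}. By \eqref{eta}, in the $E$ norms, $\nabla\eta$ and $g$ have order $0$; $b$, $q$, $r$, $n$, $u_2$ and $U\nabla\eta$ have order $1$; and $Un=-rU\nabla^\perp\eta$ has order $2$. By \eqref{lin}, from $E$ to $F$, the operators $\partial_t$ and $\nu\nabla^2$ preserve the order and $\partial_x$ lowers it by one. Therefore
$$
(D-\nu\Delta)n=(\partial_t-\nu\Delta)n+\partial_x(Un)\qquad\text{and}\qquad r\partial_x(q+n)
$$
have order $1$ in $\FF$. If $f$ has order $1$, then $\nu(\Delta^\eta-\Delta)f$ is a sum of products of $\nu\nabla^2f$ or $\nu\nabla g\,\partial_zf$ by powers of $g$, and has order $1$. The term $\nu\mathcal R$ has order $1$ by the first inequality of \eqref{eta}. Finally
$$
P_2\nabla\eta=\bigl(\partial_tu_2+r\partial_xu_2-\nu\Delta^\eta u_2\bigr)\nabla\eta+\partial_xu_2\,(U\nabla\eta)
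$$
has order $1$ for the same reasons.
\end{proof}

\subsection{Continuation of the shear layer to negative times}\label{past}

\begin{lemma}\label{cutoff}
If $K$ is large enough, depending only on $a$, there exist a scalar function $\Theta(t)$ and $b\in\EE_0$, both represented by measures on $\Gamma\cap\{\alpha=0,\ \Re\lambda\ge1/t_0\}$, with the following properties. The measure of $\Theta$ has total variation $\lesssim1$, $b$ vanishes at $z=0$, and
$$
\|b\|_{\EE_0}\lesssim(1+C_1)M^3\nu^{1/8}\eps .
$$
On $[-T,0]\times\R_+$, the functions $\Theta-1$ and $U+b(t)-\bar U(t_0+t)$ are uniformly negligible, and so is each of their derivatives.
\end{lemma}

\begin{proof}
Fix an integer $m\ge3/a$, let $\phi=\pi/2m$, and take $K\ge1/\sin(\phi/2)$. The scalar measures $h$ on $\{|\lambda|\le K\Re\lambda\}$ form a Banach algebra for the norm $\|h\|=\int(1+T\Re\lambda)\,d|h|$. We first approximate the function $t$ in this algebra. Let
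$$
h(t)=T-Th_1(1-t/T),\qquad h_1(\zeta)=\zeta\bigl(1-e^{-(M/\zeta)^m}\bigr).
$$
On $[-T,0]$, $h(t)-t$ and its derivatives are negligible.

For $|\arg\zeta|\le\phi$ we have $|h_1(\zeta)|\le2\min(|\zeta|,M^2/|\zeta|)$. For $\zeta\ge1$, Cauchy's formula thus expresses $h_1(\zeta)$ as an integral of $h_1(\zeta')/(\zeta'-\zeta)$ over the rays $\zeta'=\tau e^{\pm i\phi}$, $\tau>0$. We write, for $t\le0$,
$$
\frac1{1-t/T-\zeta'}=\int e^{\lambda t}e^{-\lambda T(1-\zeta')}\,T\,d\lambda,
$$
the integral being taken on the ray $\arg\lambda=\pm(\pi-\phi)/2$. On this ray $\Re(\lambda(1-\zeta'))=|\lambda|(1+\tau)\sin(\phi/2)$, so this measure has norm $\lesssim1/(1+\tau)$. Hence
$$
\|h\|\lesssim T+T\int_0^\infty\frac{\min(\tau,M^2/\tau)}{1+\tau}\,d\tau\lesssim MT=t_0/M .
$$

We now write $\bar U(t_0+\tau)-U=\sum_{l\ge0}\tau^lb_l$ and define
$$
\Theta(t)=e^{t/t_0}\,e^{-h(t)/t_0},\qquad b(t)=\Theta(t)\sum_{l\ge0}h(t)^l\,b_l .
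$$
Then $\|\Theta\|\lesssim1$, and the factor $e^{t/t_0}$ gives the support condition. For complex $|\tau|\le t_0/2$, the heat kernel at the times of the segment $(0,t_0+\tau]$ is bounded in $L^1$. By odd extension and \eqref{close}, $\partial_z^2\bar U$ is then bounded in $L^2\cap L^\infty$, and $\bar U(t_0+\tau)-U$ is $O((1+C_1)\nu t_0)$ in this space. Interpolation and Cauchy's inequalities give, for $j\le2$,
$$
(\nu t_0)^{j/2}\|\partial_z^jb_l\|_{L^2\cap L^\infty}\lesssim(1+C_1)\,\nu t_0\,(2/t_0)^l .
$$
On the support of $b$ we have $\delta^2\le\nu t_0$. In the slow case we also have $\delta^{-1/2}\le\eps^{-1/2}(1+T\Re\lambda)$. So the series converges, and $\|b\|_{\EE_0}\lesssim(1+C_1)\eps^{-1/2}\nu t_0$. In both cases $\eps^{-1/2}\nu t_0\le M^3\nu^{1/8}\eps$.

Finally $b=\Theta\,(\bar U(t_0+h)-U)$, and each derivative of $\bar U$ is bounded by a power of $\nu^{-1}$ at times $\approx t_0$. The last assertion follows.
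\end{proof}

\subsection{Proof of Theorem \ref{general}}

\subsubsection*{Construction of the instability}

If $L=\infty$, let $\mathfrak p$ be the uniform probability on $I_0$. If $L<\infty$, let $\mathfrak p$ be the Dirac mass at a point of $I_0\cap(2\pi/\eps L)\mathbb Z$, which exists if $L_0=2\pi/|I_0|$. With $\lambda=\eps^2\lambda_*(\ha)$ and $\alpha=\eps\ha$, we set
$$
q^{lin}=2\Re\int e^{\lambda(t+1)+i\alpha x}q[\psi_{\ha}]\,d\mathfrak p(\ha),
$$
and we define $f^{lin}$ in the same way from $f_{\ha}$. By Lemma \ref{mode}, $\|q^{lin}\|_\EE\lesssim1$, $\cL q^{lin}\equiv f^{lin}$ and $\|f^{lin}\|_\FF\lesssim\nu^{1/8}$.

Let $\Theta$ and $b$ be given by Lemma \ref{cutoff}, and let $\sigma_0>0$ be small. We look for $q=\sigma_0\eps q^{lin}+\tilde q$ with
\beq\label{fix}
\tilde q=-S\bigl(\sigma_0\eps\,\Theta f^{lin}+\cN_1q+\cN_2(q)\bigr).
\eeq
We work in the closed set of admissible $\tilde q\in\EE$ which have norm at most $\sigma_0\eps$ and are carried by $\Gamma_1\cup\Gamma_2$, where
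$$
\Gamma_1=\Gamma_0\cap\bigl\{|\ha|\in I_0,\ \Re\hl\ge\Re\lambda_*(|\ha|)+M^{-3}\bigr\},\qquad\Gamma_2=\Gamma_0\cap\{\Re\hl\ge3\Lambda/2\}.
$$
By Lemma \ref{roots}, $R\lesssim M^{3k}\le\nu^{-3/40}$ on $\Gamma_1$ and $R\lesssim1$ on $\Gamma_2$. So Proposition \ref{inverse} applies on both sets.

A factor $\Theta$ or $b$ leaves $\alpha$ unchanged and increases $\Re\hl$ by at least $M^{-3}$. Thus $\Theta f^{lin}$ and $\cN_1q$ are carried by $\Gamma_1\cup\Gamma_2$. Since $q$ is carried by $\{\Re\hl\ge3\Lambda/4\}$, the term $\cN_2(q)$ is carried by $\Gamma_2$.

We have $M^{3k+3}\nu^{1/8}=\nu^{1/20}$. By Lemmas \ref{nonlinear} and \ref{cutoff}, the right side of \eqref{fix} has Lipschitz constant $\lesssim\sigma_0+o(1)$ and norm $\lesssim(\sigma_0+o(1))\sigma_0\eps$. For $\sigma_0$ small, depending only on $U$, and then $\nu$ small, there is a fixed point, and
\beq\label{sol}
\|\tilde q\|_\EE\lesssim\sigma_0^2\eps,\qquad\cL q+\cN\equiv\sigma_0\eps(1-\Theta)f^{lin}.
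\eeq

Let $\tilde U=U+b$ and $w^{app}=V^{app}-\tilde U(t,y)e_1$. By \eqref{u},
\beq\label{wapp}
w^{app}(t,x,z+\eta)=q+n+\bigl(\tilde U(t,z)-\tilde U(t,z+\eta)\bigr)e_1 .
\eeq
By \eqref{eta} and \eqref{decay}, on $[-T,-1]$ this field belongs to $C^1_tL^2\cap C_tH^2$, and
\beq\label{small}
\|w^{app}(t)\|_{L^\infty}\lesssim1,\qquad\|w^{app}(t)\|_{H^1}\le\nu^{-C}e^{\Lambda\eps^2t/2}.
\eeq
For $z\in[z_0\eps,2z_0\eps]$ we have $|\eta|\le z\|\partial_z\eta\|_{L^\infty}\lesssim\sigma_0\eps$. In the same way, the part of $\eta$ which comes from $\tilde q$ is $O(\sigma_0^2\eps)$. Moreover $n=O(\sigma_0^2\eps)$ and $b=o(\eps)$. Thus, for these $z$, \eqref{wapp} and \eqref{q} give
\beq\label{lower}
w_1^{app}(t,x,z+\eta)=2\sigma_0\eps\,\Re\int e^{\lambda(t+1)+i\alpha x}\psi_{\ha}'(z)\,d\mathfrak p+O(\sigma_0^2\eps).
\eeq
We decrease $\sigma_0$ if necessary. By Lemma \ref{mode}, $w_1^{app}(-1)\ge\sigma_0z_0\eps/2$ for these $z$ and for $|x|$ less than a small constant. This is a set of area $\gtrsim\eps$.

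\subsubsection*{Removing the force}

A curl free field of $L^2(\Omega_L)$ is a gradient. Hence \eqref{NSq} and \eqref{sol} show that, on $[-T,-1]$, $w^{app}$ solves
\beq\label{pert}
\partial_tw+(\bar Ue_1+w)\cdot\nabla w+w_2\,\partial_y\bar U\,e_1+\nabla p-\nu\Delta w=f^{app},
\eeq
in the variables $(x,y)$, with $\bar U=\bar U(t_0+t,y)$. The force $f^{app}$ is the sum of
$$
\bigl(f^0(t,z)-f^0(t,z+\eta)\bigr)e_1,\qquad\sigma_0\eps(1-\Theta)(f^{lin}-f_2^{lin}g),
$$
$$
(\bar U-\tilde U)\partial_xw^{app}+w_2^{app}\,\partial_y(\bar U-\tilde U)e_1 .
$$
By Lemma \ref{cutoff}, the factors $\partial_zf^0$, $1-\Theta$, $\bar U-\tilde U$ and $\partial_y(\bar U-\tilde U)$ are negligible in $L^\infty$. The factors $\eta$, $f^{lin}$, $w^{app}$ and $\partial_xw^{app}$ are bounded in $L^2$ by a power of $\nu^{-1}$. So $f^{app}$ is negligible in $L^2(\Omega_L)$.

Let $t_1=-2-T^\nu$, which exceeds $-T$ for $\nu$ small. Let $w$ be the Leray solution of \eqref{pert} with zero right hand side, no slip condition and $w(t_1)=w^{app}(t_1)$. In two dimensions it is unique, global, and smooth for $t>t_1$ \cite{Te}. Then $\bar Ue_1+w$ solves \eqref{NS}. The difference $v=w-w^{app}$ satisfies
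$$
\frac12\frac d{dt}\|v\|_{L^2}^2+\nu\|\nabla v\|_{L^2}^2\le\|\bar Ue_1+w^{app}\|_{L^\infty}\|v\|_{L^2}\|\nabla v\|_{L^2}+\|f^{app}\|_{L^2}\|v\|_{L^2}.
$$
Gronwall's lemma loses a factor $\exp(CT/\nu)\le\exp(\nu^{-2})$. Hence $v$ is negligible in $L^2$ on $[t_1,-1]$.

\subsubsection*{Conclusion}

Since $v(-1)$ is negligible in $L^2$, the lower bound on $w_1^{app}(-1)$ gives $\|w(-1)\|_{L^\infty}\ge\sigma_0z_0\eps/4$. We set $\sigma=\sigma_0z_0/8$.

It remains to bound $w(t_1+1)$ in $H^s$. As $\partial_y\bar U$ is bounded, the energy inequality gives $\|w(t)\|_{L^2}\lesssim\|w(t_1)\|_{L^2}$ on $[t_1,t_1+1]$. Dilating $t$, $x$ and $y$ by $\nu^{-1}$ turns \eqref{pert} into the same equation with unit viscosity, around a shear flow whose derivatives are bounded uniformly in $\nu$. For that equation, energy estimates on the time derivatives and the regularity theory of the Stokes problem \cite{Te} give the usual smoothing estimate: the $H^s$ norm after one unit of time is at most $C_s$ times the initial $L^2$ norm, if the latter is at most $1$. We apply it on $[t_1+1-\nu,t_1+1]$. With \eqref{small} we get, for $C_0$ large,
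$$
\|w(t_1+1)\|_{H^s}\le\nu^{-C(N,s)+\Lambda C_0/2}\le\nu^N .
$$
In the original time, $t_1+1$ and $-1$ are $t^\nu$ and $t^\nu+T^\nu$. This proves Theorem \ref{general}. \qed

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{main}}

Let $\tau=\nu t^\nu\le\nu t_0\le\nu^{2/5}$ and let $m$ be a large integer. We apply Theorem \ref{general} with
$$
\bar U(0)=\sum_{j<m}\frac{(-\tau)^j}{j!}\,U^{(2j)} .
$$
This function vanishes at $0$ and satisfies \eqref{close}. The odd extension of $U$ is smooth, and
$$
\frac d{d\tau}\Bigl(e^{\tau\partial_y^2}\sum_{j<m}\frac{(-\tau)^j}{j!}U^{(2j)}\Bigr)=\frac{(-\tau)^{m-1}}{(m-1)!}\,e^{\tau\partial_y^2}U^{(2m)} .
$$
Hence $u_0=\bar U(t^\nu)-U$ satisfies $\|u_0\|_{H^s}\le\tau^m\|U^{(2m)}\|_{H^s}$. This is smaller than any prescribed power of $\nu$ if $m$ is large.

We take $V^\nu(t)=(\bar Ue_1+w)(t^\nu+t)$. By the maximum principle, $|\bar U(t^\nu+t)-U^\nu(t)|\le\|u_0\|_\infty\le\sigma\eps$. Since $N$ and $s$ are arbitrary in Theorem \ref{general}, we obtain \eqref{m1} and \eqref{m2}.

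If $L\le\nu^{-N}$, then $u_0e_1$ has norm $L^{1/2}\|u_0\|_{H^s}$ in $H^s(\Omega_L)$, and we include it in $w_0$. If $U=e^{\tau_0\partial_y^2}U_-$ for a profile $U_-$ and some $\tau_0>0$, we choose instead $\bar U(0)=e^{(\tau_0-\tau)\partial_y^2}U_-$, which gives $u_0=0$. \qed

\subsection{Proof of Theorem \ref{delay}}

We apply Theorem \ref{general} with $\bar U=U^\nu$, and note that $t^\nu\le t_0\le\nu^{-3/80}\eps^{-2}$. \qed

\subsection{Proof of Theorem \ref{threeD}}

In the fast case a two dimensional solution is enough. In the slow case we use a nonlinear form of Squire's transformation \cite{Sq}. We may assume that $\theta<1$.

Let $\tilde\nu=\nu^{\theta/2}$. Let $V$ be the periodic solution of Theorem \ref{main} for the viscosity $\tilde\nu$, with $\eps=\tilde\nu^{1/4}$ and with $N$ and $s$ replaced by large enough numbers. Let $Z$ solve
$$
\partial_tZ+V\cdot\nabla Z=\tilde\nu\Delta Z,\qquad Z|_{y=0}=0,\qquad Z(0)=U .
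$$
Define $\phi\in(0,\pi/2)$ by $\cos\phi=\nu/\tilde\nu$. Choose horizontal orthonormal vectors $e,e'$ with $e_1=\cos\phi\,e+\sin\phi\,e'$. The field
$$
V^\nu=\cos\phi\,(V_1e+V_2e_y)+\sin\phi\,Ze',
$$
where $V$ and $Z$ are evaluated at $(t\cos\phi,\ \mathbf x\cdot e,\ y)$, $\mathbf x\in\R^2$, solves \eqref{NS} with viscosity $\nu$. It is periodic, and it has the required initial bound. The pair $(U^{\tilde\nu}e_1,U^{\tilde\nu})$ is sent to $U^\nu e_1$. The time $T^{\tilde\nu}$ becomes $\tilde\nu T^{\tilde\nu}/\nu=o(\nu^{-1})$. Since $\sin\phi\to1$, it is enough to show that $\xi=Z-U^{\tilde\nu}$ reaches a size $\gtrsim\tilde\nu$ before $T^{\tilde\nu}$.

We have
\beq\label{scalar}
V_2\,\partial_yU^{\tilde\nu}=-\partial_t\xi-\nabla\cdot(V\xi)+\tilde\nu\Delta\xi .
\eeq
Let $\varphi=\varphi_1(t-T^{\tilde\nu})\,\varphi_2(y/\eps)\sin\alpha x$, where $\alpha$ is the wave number of $q^{lin}$ and where $\varphi_1,\varphi_2\ge0$ are fixed bump functions supported in $(-1,0)$ and in $(5z_0/4,7z_0/4)$. Let $\langle\cdot\rangle$ denote the integral in $t$ and $y$ of the mean in $x$. On the support of $\varphi$, \eqref{lower} and Lemma \ref{mode} give
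$$
w_1^{app}=2\sigma_0\eps\,\Re\bigl(e^{i\alpha x}\psi_{\ha}'(y)\bigr)+O(\sigma_0^2\eps),
$$
because $\lambda=O(\eps^2)$ and $y-z=O(\sigma_0\eps)$. The field $V$ differs from $w^{app}$ by a bounded shear flow and by a term which is negligible in $L^2$. As $V$ is divergence free and $\sigma_0$ is small,
$$
-\langle V_2\,\partial_y\varphi\rangle=\langle V_1\,\partial_x\varphi\rangle\gtrsim\eps^3 .
$$
On this support $\partial_yU^{\tilde\nu}$ is close to $U'(0)\ne0$ and has bounded derivatives. Testing \eqref{scalar} against $\partial_y\varphi/\partial_yU^{\tilde\nu}$ gives $|\langle V_2\,\partial_y\varphi\rangle|\lesssim\eps^{-1}\sup|\xi|$. Hence $\sup|\xi|\gtrsim\eps^4=\tilde\nu$ on the support of $\varphi$. \qed

\subsection{Proof of Theorem \ref{Prandtl}}

Let $V$ be given by Theorem \ref{main} for the viscosity $\sqrt\nu$ and the period $L=2\pi/\sqrt\nu$. Then
$$
u^\nu(t,x,y)=V\bigl(t/\sqrt\nu,\ x/\sqrt\nu,\ y/\sqrt\nu\bigr)
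$$
solves \eqref{NS} in $\Omega_{2\pi}$ with viscosity $\nu$, and the shear layer becomes $u^P$. The $H^s$ norms change by a fixed power of $\nu$, which is absorbed by increasing $N$. Now $\eps=1$ or $\eps=\nu^{1/8}$, and \eqref{m2} gives the stated amplitudes and times. \qed

\end{document}
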